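\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\DeclareMathOperator{\Law}{Law}
\DeclareMathOperator{\Range}{Range}
\DeclareMathOperator{\dist}{dist}
\def\E{\mathsf{E}}
\def\P{\mathsf{P}}
\def\eps{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\V}{\mathcal{V}}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}
\newtheorem{Assumption}{Assumption}
\renewcommand{\theAssumption}{\Alph{Assumption}}
\numberwithin{equation}{section}

\title{Exponential ergodicity without non-degeneracy conditions on the noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider randomly forced analytic dissipative systems that have a globally stable rest state and satisfy a cone condition. We prove that, whatever directions the noise acts in, such a system is exponentially ergodic on its smallest invariant analytic set. Thus the solution started from rest always converges in law exponentially fast, and approximate controllability of the nonlinear system implies exponential ergodicity on the whole space. No H\"ormander condition and no controllability of the linearized equation are needed. Applications include reaction--diffusion systems with white noise and the Navier--Stokes equations on the sphere with bounded noise, at every viscosity.
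\end{abstract}

\section{Introduction}

Ergodic theorems for randomly forced PDEs normally start from an assumption that the noise is rich enough. In the generalized coupling framework of Butkovsky, Kulik and Scheutzow \cite{BKS}, which builds on \cite{HMS11,GMR17}, the range of the noise has to contain all determining modes. Hairer and Mattingly \cite{HM06,HM11} replaced this requirement by a H\"ormander condition. For bounded noise, Kuksin, Nersesyan and Shirikyan \cite{KNS} assume that the linearized equation is approximately controllable, from every initial point and for almost every realization of the noise. Shirikyan \cite{Sh21} combines approximate controllability with local stabilizability. Recent work reaches localized white noise \cite{LXZ,Loc} and equations without smoothing \cite{LL}. To our knowledge, all the criteria available outside the contractive and order-preserving settings require one to verify, along random trajectories, that the noise acts on every unstable direction.

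It is natural to ask what happens for an \emph{arbitrary} noise. Uniqueness of the invariant probability measure (IPM) may then fail, even for the 2D Navier--Stokes equations \cite{LLS}. On the other hand, for a noise that is diagonal in the Fourier basis, these equations are uniquely ergodic on the smallest invariant subspace containing the forced modes \cite[Theorem~2.3]{HM06}. That proof rests on an explicit computation of brackets. For a general noise there is no such computation, and the relevant invariant set need not be linear.

Our main result, Theorem~\ref{T:main}, answers the question for analytic systems that have a globally stable rest state and satisfy the cone condition from the theory of inertial manifolds. Let $M$ be the smallest analytic set containing the states reachable from rest. We show that the process is \emph{always} exponentially ergodic on $M$. The noise may have any spatial structure and any amplitude, and it may consist of one scalar random variable per unit time. Consequently, the only possible obstruction to exponential ergodicity on the whole space is a proper invariant analytic subset. In particular, approximate controllability of the nonlinear system is sufficient by itself. We also show that the range condition of \cite{BKS} can be replaced by the Kalman rank condition at the single point $0$.

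The cone condition is a real restriction. We verify it for the Navier--Stokes equations on the sphere with bounded forces, and in a bounded planar domain after adding an arbitrarily small hyperviscosity. With white noise we verify it only for Lipschitz nonlinearities. The Navier--Stokes equations with ordinary viscosity on a torus or in a planar domain are not covered, and our rates are not explicit.

The proof is a dimension count. The cone condition separates slow tangent vectors from those that contract exponentially. Let $d$ be the largest number of slow directions that the noise can produce, starting from rest. Every trajectory passes near the rest state, so it soon acquires $d$ such directions, and it never loses them. The main step is to show that $M$ has no room for one more. For this we construct equations for $M$ from generalized eigenfunctions of the Koopman operator of the unforced flow. It follows that the slow part of the difference of two nearby points of $M$ can be cancelled by a shift of the noise, and this gives a generalized coupling.

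Several ingredients come from elsewhere. The dimension count is a substitute for Nagano's theorem \cite{Na} on orbits of analytic vector fields. The Koopman eigenfunctions play the role of the normal form coordinates of Foias and Saut \cite{FS}. For cone conditions see \cite{MPS,Ze}. Non-adapted finite-rank shifts of the noise are used in \cite{KNS,Sh21,LL}. The passage from a generalized coupling to a true one is the Control-and-Reimburse strategy of \cite{BKS}, and our last step is a variant of the weak Harris theorem \cite{HMS11}.

Section~2 contains the general results and their proofs. Section~3 treats reaction--diffusion systems, and Section~4 treats fluid equations. A total variation bound is proved in the Appendix.

\section{A general criterion for exponential ergodicity}

\subsection{Setting and notation}

Let $H$ be a real separable Hilbert space and $E$ a real separable Banach space. Let $\eta_1,\eta_2,\dots$ be i.i.d.\ random elements of $E$, and let $\K$ be the support of their law. Given $F\colon H\times E\to H$, we study the Markov chain
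$$
u_n=F(u_{n-1},\eta_n),\qquad n\ge1.
$$
Its transition probabilities and transition operators are denoted by $P_n$. We write $u_n=F_n(u_0,\eta)$ with $\eta=(\eta_1,\dots,\eta_n)$, and
$$
S:=F(\cdot,0),\qquad J_n:=D_uF_n,\qquad A_n:=D_\eta F_n .
$$
For a nonnegative Borel function $\vartheta$ of two points, $W_\vartheta(\mu,\mu')$ is the infimum of $\int\vartheta\,d\lambda$ over all couplings $\lambda$ of $\mu$ and $\mu'$. We put $W:=W_{\|\cdot\|\wedge1}$ and write $d_{TV}$ for the total variation distance.

A map between real Banach spaces is \emph{analytic} if it extends holomorphically to a complex neighbourhood of each point. An \emph{analytic set} is the set of common zeros of a family of analytic functions $H\to\R$. A set $Z\subset H$ is \emph{invariant} if $F(Z\times\K)\subset Z$. Let
$$
\mathcal R:=\bigcup_{n\ge1}F_n(\{0\}\times\K^n)
$$
be the set of states reachable from rest, and let $M$ be the smallest analytic set containing $\mathcal R$.

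\subsection{Main results}

The first assumption expresses smoothing and the stability of the unforced system.

\begin{Assumption}\label{A}
The map $F$ is analytic from $H\times E$ to a Banach space $H_1$ compactly embedded in $H$. Further, $S(0)=0$, the spectral radius of $L:=DS(0)$ is less than $1$, and $S^n(u)\to0$ for every $u\in H$.
\end{Assumption}

Since $0$ is then asymptotically stable, $S^n\to0$ uniformly on compact sets.

\begin{Assumption}\label{B}
We have $0\in\K$. There are bounded finite-rank projections $p_k$ on $E$ whose ranges $E_k$ increase and have dense union, such that $p_k\eta_1$ is independent of $\eta_1-p_k\eta_1$ and has a density of bounded variation on $E_k$.
\end{Assumption}

This holds for the uniform law on $[-1,1]\subset E=\R$. It also holds for the Wiener measure, with $p_k$ the piecewise linear interpolation on a dyadic grid. It says nothing about how the noise enters the equation.

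\begin{Assumption}\label{C}
There is a function $V\colon H\to[1,\infty]$ such that the sets $\{V\le R\}$, $R<\infty$, are compact, the set $X:=\{V<\infty\}$ is invariant and contains $0$, and:
\begin{enumerate}
\item $P_1V\le\gamma V+K$ on $X$ for some $\gamma\in(0,1)$, $K>0$, and $P_1V$ is bounded on bounded subsets of $X$;
\item $\|D_uF\|\le\Gamma$ on $\mathrm{conv}(X)\times\K$ for some $\Gamma\ge1$.
\end{enumerate}
\end{Assumption}

If $\K$ is compact and $X\ni0$ is a compact invariant set, then Assumption~\ref{C} holds with $V=1$ on $X$ and $V=\infty$ elsewhere. The last assumption is the cone condition. In applications it comes from a gap in the spectrum of the dissipative operator.

\begin{Assumption}\label{D}
There are $a,\eps\in(0,1)$ and quadratic forms $Q_u$ on $H$, depending norm-continuously on $u\in X$, such that $|Q_u(v)|\le\|v\|^2$ and
\begin{equation}\label{cone}
Q_{F(u,\eta)}(v')\ge a^2Q_u(v)+\eps\|v'\|^2,\qquad v':=D_uF(u,\eta)v,
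\end{equation}
for all $u\in X$, $\eta\in\K$, $v\in H$.
\end{Assumption}

\begin{Theorem}\label{T:main}
Suppose that Assumptions {\rm\ref{A}--\ref{D}} hold. Then the chain has a unique IPM $\pi$ concentrated on $M\cap X$, and there are $C,c>0$ such that
\begin{equation}\label{rate}
W(P_n(u,\cdot),\pi)\le C\,V(u)^{1/2}e^{-cn},\qquad n\ge0,
\end{equation}
for every $u\in M\cap X$, and in particular for $u=0$.
\end{Theorem}

Subtracting $\frac\eps2Q_{F(u,\eta)}(v')$ from both sides of \eqref{cone} shows that $a$ may be increased slightly at the cost of halving $\eps$. As $L$ is compact, we may therefore assume that it has no spectrum on the circle $\{|z|=a\}$. Let $H=H_+\oplus H_-$ be the corresponding spectral decomposition, with $H_+$ belonging to $\{|z|>a\}$. Let $P_+$ be the projection onto $H_+$ along $H_-$, and put $N:=\dim H_+<\infty$.

\begin{Theorem}\label{T:global}
Suppose that Assumptions {\rm\ref{A}--\ref{D}} hold, together with one of the following conditions:
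\begin{itemize}
\item[\rm(i)] $H$ has no proper nonempty invariant analytic subset;
\item[\rm(ii)] the set $\bigcup_nF_n(\{0\}\times E^n)$ is dense in some ball of $H$;
\item[\rm(iii)] the spaces $L^kP_+\Range D_\eta F(0,0)$, $k\ge0$, span $H_+$.
\end{itemize}
Then $\pi$ is the only IPM concentrated on $X$, and \eqref{rate} holds for every $u\in X$.
\end{Theorem}

In (ii) the controls may be arbitrarily large, even if the noise is small, and the control time is not restricted.

\begin{Remark}
The set $M$ cannot be omitted from Theorem~\ref{T:main}. Take $H=E=\R$, let $\eta_1$ be uniform on $[-1,1]$, and put $F(u,\eta)=(\frac12+b\eta^2)u/\sqrt{1+u^2}$, $b>0$. The assumptions hold with $X$ an interval and $Q_u(v)=v^2$, and $M=\{0\}$. For large $b$ the function $|u|^{-1/4}$ is a Lyapunov function on $X\setminus\{0\}$, so each open half-line carries another IPM.
\end{Remark}

\subsection{The directions reached by the noise}

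Assumptions \ref{A}--\ref{D} are in force until the end of Section~2.

\begin{Lemma}\label{L:uniq}
An analytic function on $E^n$ that vanishes on $\K^n$ is identically zero. Moreover, $F(M\times E)\subset M$.
\end{Lemma}

\begin{proof}
By independence, $\K$ is the direct sum of the supports of $p_k\eta_1$ and $\eta_1-p_k\eta_1$. The second support contains $0$, because $0\in\K$. Hence $\K\cap E_k$ has positive Lebesgue measure in $E_k$. The function therefore vanishes on every $E_k^n$, and so on $E^n$.

Let an analytic function $h$ vanish on $\mathcal R$. For $x\in\mathcal R$ the function $h(F(x,\cdot))$ vanishes on $\K$, hence on $E$. Thus for each $\zeta\in E$ the function $h(F(\cdot,\zeta))$ vanishes on $\mathcal R$, hence on $M$.
\end{proof}

We omit the base point of $Q$ when it is clear. A vector $v$ is called \emph{positive} if $Q(v)>0$, and a subspace is positive if all its nonzero vectors are. Consider a trajectory in $X$ with noise values in $\K$, and let $v_n:=J_nv$. Iterating \eqref{cone} and using $Q\le\|\cdot\|^2$, we obtain for $m<n$
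\begin{align}
Q(v_m)>0\quad&\Longrightarrow\quad Q(v_n)\ge\eps\|v_n\|^2,\quad Q(v_n)\ge\Bigl(\frac{a^2}{1-\eps}\Bigr)^{n-m}Q(v_m);\label{pos}\\
Q(v_n)\le0\quad&\Longrightarrow\quad \eps\|v_n\|^2\le-a^{2(n-m)}Q(v_m).\label{neg}
\end{align}
In particular, a positive subspace is mapped to a positive subspace of the same dimension. At the rest state,
\begin{equation}\label{atzero}
Q_0\ge\eps\|\cdot\|^2\ \text{ on }H_+,\qquad Q_0\le0\ \text{ on }H_-.
\end{equation}
Indeed, for $v\in H_+$ we have $Q_0(v)\ge\eps\|v\|^2+a^{2n}Q_0(L^{-n}v)$, and the last term tends to zero. The second inequality follows from \eqref{pos}.

We now introduce the Koopman operator. Choose an equivalent, conjugation invariant norm on the complexification of $H$ in which $\|L\|<1$. Let $B$ be a small open ball around $0$ in this norm. Then $S$ is holomorphic on $B$ and maps it into $\theta B$ for some $\theta<1$. The set $S(B)$ is relatively compact, since it is bounded in the complexification of $H_1$. Consider
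$$
Th:=h\circ S
$$
on the Banach space of bounded holomorphic functions on $B$. This operator is compact by the Cauchy estimates and the Arzel\`a--Ascoli theorem. Increasing $a$ slightly, without changing $H_\pm$, we may assume that $T$ has no spectrum on $\{|z|=a\}$ either. Let $\Pi$ be its Riesz projection for $\{|z|>a\}$. It has finite rank and preserves the functions that are real on $B\cap H$. Since $D(Th)(0)=Dh(0)L$, we have
\begin{equation}\label{riesz}
\|T^j(I-\Pi)\|\le Ca^j,\qquad D(\Pi h)(0)=Dh(0)P_+ .
\end{equation}

Let $\V$ be the finite-dimensional space of real functions in the range of $\Pi$. The operator $T$ is invertible on $\V$. Every $h\in\V$ extends to an analytic function on all of $H$ by the formula $h(u):=(T^{-j}h)(S^ju)$ with $j$ large, and $Th=h\circ S$ remains valid. All eigenvalues of $T|_\V$ exceed $a$ in modulus. Therefore, for any linear functional $\lambda$ on $\V$ and any $h\in\V$,
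\begin{equation}\label{exppol}
\lambda(T^jh)=O(a^j)\ \text{ as }j\to\infty\quad\Longrightarrow\quad\lambda(h)=0 .
\end{equation}
Define the analytic map $\Theta\colon H\to\V^*$ by $\Theta(u)(h):=h(u)$.

\begin{Lemma}\label{L:kernel}
Let $u\in X$, $v\in H$ and $v_j:=DS^j(u)v$. Then $D\Theta(u)v\ne0$ if and only if $v_j$ is positive for some $j$.
\end{Lemma}

\begin{proof}
If no $v_j$ is positive, then $\|v_j\|=O(a^j)$ by \eqref{neg}. Hence, for $h\in\V$, we have $D(T^jh)(u)v=Dh(S^ju)v_j=O(a^j)$, and \eqref{exppol} gives $Dh(u)v=0$.

Conversely, let $D\Theta(u)v=0$, and take $i$ with $x:=S^iu\in B$. Then $D\Theta(x)v_i=0$. For a linear functional $\varphi$ on $H$ of norm one, \eqref{riesz} and the Cauchy estimates give
$$
\varphi(v_{i+j})=D(T^j\varphi)(x)v_i=D\bigl(T^j(I-\Pi)\varphi\bigr)(x)v_i=O(a^j),
$$
uniformly in $\varphi$. By \eqref{pos}, no $v_j$ is positive.
\end{proof}

The number of slow directions that the noise can produce is
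$$
d:=\max_{n\ge1,\ \zeta\in E^n}\ \operatorname{rank}D_\zeta\bigl[\Theta(F_n(0,\zeta))\bigr].
$$
By Lemma~\ref{L:uniq}, applied to a $d\times d$ minor, the maximum is attained at some $n_*$ and $\zeta_*\in\K^{n_*}$. Fix a $d$-dimensional subspace $E_*\subset E^{n_*}$ on which the corresponding derivative is injective. Put $x_*:=F_{n_*}(0,\zeta_*)\in X$.

\begin{Lemma}\label{L:lower}
For some $n$ and $\zeta\in\K^n$, the range of $A_n(0,\zeta)$ contains a positive subspace of dimension $d$.
\end{Lemma}

\begin{proof}
The map $D\Theta(x_*)$ is injective on the $d$-dimensional space $Z:=A_{n_*}(0,\zeta_*)E_*$. By Lemma~\ref{L:kernel}, \eqref{pos} and the compactness of the unit sphere of $Z$, the space $DS^j(x_*)Z$ is positive and $d$-dimensional for some $j$. Take for $\zeta$ the sequence $\zeta_*$ followed by $j$ zeros.
\end{proof}

The matching upper bound is the key step. Let $\V_0$ consist of those $h\in\V$ that vanish on $\mathcal R$, and hence on $M$. Put
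$$
\mathcal T_u:=\{v\in H\colon Dh(u)v=0\text{ for all }h\in\V_0\}.
$$

\begin{Proposition}\label{P:upper}
For every $u\in X$, the positive subspaces of $\mathcal T_u$ have dimension at most $d$, and those of $H$ have dimension at most $N$.
\end{Proposition}

\begin{proof}
\emph{Step 1: an equation that holds eventually.} The points $\Theta(F_{n_*}(0,\zeta_*+z))$ with small $z\in E_*$ form a $d$-dimensional analytic submanifold $\Sigma$ of $\V^*$. Near $\Theta(x_*)$ write $\Sigma=\{g=0\}$, where $g$ is an analytic submersion. The vector-valued function
$$
G_0(u):=g\bigl(\Theta(F_{n_*}(u,\zeta_*))\bigr)
$$
is analytic near $0$. We claim that for every $x\in\mathcal R$
\begin{equation}\label{event}
G_0(S^jx)=0\quad\text{for all sufficiently large }j .
\end{equation}
Let $x=F_n(0,\xi)$ and $x_j(s):=S^jF_n(0,s\xi)$. For large $j$ the curve $x_j([0,1])$ lies in the domain of $G_0$. The map
$$
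\R\times E_*\ni(s,z)\mapsto\Theta\bigl(F_{n_*}(x_j(s),\zeta_*+z)\bigr)
$$
is the composition of $\Theta\circ F_{n+j+n_*}(0,\cdot)$ with an affine map, so its rank never exceeds $d$. At $(0,0)$ its derivative in $z$ has rank $d$. By the constant rank theorem, it maps a neighbourhood of $(0,0)$ into $\Sigma$. Hence $G_0(x_j(s))=0$ for small $s$. By analyticity this holds for $s=1$, which is \eqref{event}.

\emph{Step 2: an equation that holds exactly.} Take $k$ so large that $G:=G_0\circ S^k$ is holomorphic and bounded on $B$. Put $h:=\Pi G$, componentwise. For $x\in\mathcal R$ and large $j$, \eqref{event} and \eqref{riesz} give
$$
(T^jh)(x)=h(S^jx)=-\bigl((I-\Pi)G\bigr)(S^jx)=O(a^j).
$$
By \eqref{exppol}, $h(x)=0$. Thus the components of $h$ belong to $\V_0$, and $Dh(0)=DG(0)P_+$.

By \eqref{atzero}, \eqref{pos} and Lemma~\ref{L:kernel}, the map $D\Theta(x_*)J_{n_*}(0,\zeta_*)L^k$ is injective on $H_+$. The kernel of $Dg(\Theta(x_*))$ has dimension $d$. Therefore
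\begin{equation}\label{dimker}
\dim\bigl(H_+\cap\ker DG(0)\bigr)\le d .
\end{equation}

\emph{Step 3: transport to the rest state.} Let $Z$ be a finite-dimensional positive subspace at $u$, and let $Z_j:=DS^j(u)Z$. Since $S^ju\to0$, \eqref{pos} and \eqref{atzero} give, for large $j$ and $v\in Z_j$,
$$
\tfrac\eps2\|v\|^2\le Q_0(v)\le Q_0(v)-Q_0(v-P_+v)\le C\|P_+v\|\,\|v\| .
$$
Hence $\|v\|\le C\|P_+v\|$ on $Z_j$, and $\dim Z=\dim P_+Z_j\le N$.

Suppose now that $Z\subset\mathcal T_u$. Since $S\mathcal R\subset\mathcal R$, we have $T\V_0\subset\V_0$, and so $Z_j\subset\mathcal T_{S^ju}$. Consequently, uniformly in $v\in Z_j$,
$$
|DG(0)P_+v|=|(Dh(0)-Dh(S^ju))v|\le o(1)\|P_+v\|,\qquad j\to\infty .
$$
Any limit point of $P_+Z_j$ in the Grassmannian of $H_+$ thus lies in $\ker DG(0)$. By \eqref{dimker}, $\dim Z\le d$.
\end{proof}

From now on, $Y$ denotes either the set $M\cap X$ or, provided that $d=N$, the set $X$. In both cases $Y$ is invariant. We call $\rho\in H$ a \emph{secant} at $u\in Y$ if it is the weak limit of $(u_k'-u_k)/\|u_k'-u_k\|$ for some points $u_k\ne u_k'$ of $Y$ converging to $u$.

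Put $K_1:=K/(1-\gamma)$, $\gamma_1:=(1+\gamma)/2$ and $R_0:=1+4K_1/(1-\gamma)$. Then
\begin{equation}\label{lyap}
P_nV\le\gamma^nV+K_1\ \text{ on }X,\qquad \gamma s+2K_1\le\gamma_1s\ \text{ for }s\ge R_0 .
\end{equation}

\begin{Proposition}\label{P:linear}
There are $\delta_0,C_0>0$ such that for all $\delta\in(0,\delta_0]$, $n\ge1$, $u\in Y$ and all secants $\rho$ at $u$,
$$
\E\,\dist\bigl(J_n(u,\eta)\rho,\ \Range A_n(u,\eta)\bigr)^\delta\le C_0a^{\delta n}V(u).
$$
\end{Proposition}

\begin{proof}
Let $\tau$ be the first $n\ge1$ for which $\Range A_n$ contains a positive subspace of dimension $d$. By \eqref{pos}, this property persists after time $\tau$. The set $\{\tau\le m\}$ is relatively open in $X\times\K^m$.

We first bound the tail of $\tau$. A long sequence of zeros, followed by the sequence from Lemma~\ref{L:lower}, gives $\tau\le m$ for some $m$ and all $u\in\{V\le R_0\}$. So $\P_u(\tau\le m)$ is positive and lower semicontinuous on this compact set, and it is bounded below there by some $p>0$. For small $\beta>0$, \eqref{lyap} gives
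$$
\E_u\bigl[1+\beta V(u_m);\,\tau>m\bigr]\le
\begin{cases}1-p/2,&V(u)\le R_0,\\ 1+\beta\gamma_1V(u),&V(u)>R_0.\end{cases}
$$
The right-hand side is at most $\kappa(1+\beta V(u))$ for some $\kappa<1$. The range of $A_{i+m}$ contains the range of the operator $A_m$ of the chain restarted at time $i$. Hence the Markov property yields
\begin{equation}\label{tail}
\P_u(\tau>km)\le\kappa^k(1+\beta V(u)).
\end{equation}

Next, the space $\Range A_n+\R J_n\rho$ contains no positive subspace of dimension $d+1$. If $d=N$, this is the second claim of Proposition~\ref{P:upper}. If $Y=M\cap X$, then for $h\in\V_0$ the function $h\circ F_n$ vanishes on $M\times E^n$ by Lemma~\ref{L:uniq}. Differentiating in the noise and along $\rho$, we see that the space lies in $\mathcal T_{u_n}$, and the first claim applies.

Let now $n>i:=\tau+1$. By \eqref{pos}, $\Range A_i$ contains a $d$-dimensional space $Z$ on which $Q\ge\eps\|\cdot\|^2$. Its image $Z_n$ at time $n$ is a $d$-dimensional positive subspace of $\Range A_n$. Choose $z\in Z$ so that the image $r_n$ of $r_i:=J_i\rho-z$ is $Q$-orthogonal to $Z_n$. Then $Q(r_n)\le0$, since otherwise $Z_n\oplus\R r_n$ would be positive. By \eqref{neg},
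$$
\eps\|r_n\|^2\le a^{2(n-i)}\bigl(\Gamma^{2i}+2\Gamma^i\|z\|-\eps\|z\|^2\bigr)\le(1+\eps^{-1})a^{2(n-i)}\Gamma^{2i}.
$$
Thus $\dist(J_n\rho,\Range A_n)\le Ca^n(\Gamma/a)^\tau$. For $n\le\tau+1$ the same bound follows from $\|J_n\rho\|\le\Gamma^n$. It remains to apply \eqref{tail}.
\end{proof}

\subsection{The generalized coupling}

Fix $\delta\in(0,\delta_0]$ with $\delta<1$ and $\Gamma^\delta\gamma<1$. For $u,u'\in Y$ put
$$
U(u,u'):=V(u)+V(u'),\qquad\vartheta(u,u'):=(\|u-u'\|\wedge1)^{\delta/2}\,U(u,u')^{1/2}.
$$

\begin{Lemma}\label{L:local}
There are $n\ge1$ and $r\in(0,1]$ such that
$$
W_\vartheta(P_n(u,\cdot),P_n(u',\cdot))\le\tfrac12\vartheta(u,u')\qquad\text{for all }u,u'\in Y\text{ with }\|u-u'\|\le r .
$$
\end{Lemma}

\begin{proof}
Choose $n$ so that $(1+2K_1)\max\{C_0a^{\delta n},(\Gamma^\delta\gamma)^n\}<1/4$. For any coupling $(x,x')$ of the two laws, the Cauchy--Schwarz inequality and \eqref{lyap} give
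\begin{equation}\label{CS}
(\E\vartheta(x,x'))^2\le\E(\|x-x'\|\wedge1)^\delta\cdot\bigl(\gamma^nU(u,u')+2K_1\bigr).
\end{equation}
If $U(u,u')\ge\gamma^{-n}$, we use the same noise for both points. The right-hand side is then at most $(1+2K_1)(\Gamma^\delta\gamma)^n\vartheta(u,u')^2$, which suffices.

Hence, if the lemma fails for this $n$, it fails along pairs $y_k\ne y_k'$ with $U(y_k,y_k')\le\gamma^{-n}$ and $t_k:=\|y_k'-y_k\|\to0$. Passing to a subsequence, we may assume that $y_k\to u\in Y$ and that $(y_k'-y_k)/t_k$ converges weakly to a secant $\rho$. Note that $V(u)\le\liminf U(y_k,y_k')$. Below, $J_n$ and $A_n$ are evaluated at $(u,\eta)$, and $\Delta(\eta):=\dist(J_n\rho,\Range A_n)$.

\emph{The control.} Fix $\alpha>0$. By Lusin's theorem, $\Delta$ is continuous on a compact set $\mathcal C\subset\K^n$ of probability at least $1-\alpha$. Cover $\mathcal C$ by finitely many open balls $B_i$ with centres $\zeta^i\in\mathcal C$, and choose $z_i\in\bigcup_lE_l^n$, so that:
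\begin{itemize}
\item $\|J_n\rho+A_nz_i\|\le\Delta(\zeta^i)+\alpha$ on $B_i$, and $\Delta(\zeta^i)\le\Delta+\alpha$ on $B_i\cap\mathcal C$;
\item $DF_n$ is bounded on the product of a neighbourhood of $u$ with the ball concentric to $B_i$ of twice the radius.
\end{itemize}
Take Lipschitz functions $\chi_i\ge0$ that vanish outside $B_i$ and satisfy $\sum\chi_i\le1$, with equality on $\mathcal C$. Put $\Phi:=\sum\chi_iz_i$. By convexity, $\|J_n\rho+A_n\Phi\|$ is at most $\Delta+2\alpha$ on $\mathcal C$ and at most $\Gamma^n+\alpha$ on $\K^n$. By Proposition~\ref{P:linear} and the choice of $n$, we can fix $\alpha$ so small that
\begin{equation}\label{Phi}
(1+2K_1)\,\E\|J_n\rho+A_n\Phi\|^\delta<V(u)/4 .
\end{equation}
Our generalized coupling is the pair $F_n(y_k,\eta)$, $F_n(y_k',\eta+t_k\Phi(\eta))$. Since $J_n$ is compact, for each $\eta$
$$
t_k^{-1}\bigl(F_n(y_k',\eta+t_k\Phi(\eta))-F_n(y_k,\eta)\bigr)\to J_n\rho+A_n\Phi\quad\text{in }H .
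$$
For large $k$ the left-hand side is bounded uniformly in $\eta\in\K^n$, by Assumption~\ref{C}.2 and the choice of the balls.

\emph{The reimbursement.} By Lemma~\ref{L:shift} and the coupling and gluing lemmas, there is $\eta'$ with the law of $\eta$ such that $\P(\eta'\ne\eta+t_k\Phi(\eta))\le Ct_k=o(t_k^\delta)$. Apply \eqref{CS} to the true coupling $F_n(y_k,\eta)$, $F_n(y_k',\eta')$. Dominated convergence and \eqref{Phi} give
$$
\limsup_{k\to\infty}\frac{W_\vartheta(P_n(y_k,\cdot),P_n(y_k',\cdot))^2}{\vartheta(y_k,y_k')^2}\le\frac{(1+2K_1)\,\E\|J_n\rho+A_n\Phi\|^\delta}{V(u)}<\frac14 .
$$
This contradicts the choice of $y_k,y_k'$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:main}]
We prove uniqueness and \eqref{rate} on $Y$, for either choice of $Y$. Take $n,r$ from Lemma~\ref{L:local}. For $\beta\in(0,1]$, to be chosen later, put
$$
\varrho:=\min\{2r^{-\delta/2}\vartheta,\ 1+\beta U^{1/2}\}.
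$$
Call a pair of points \emph{close} if the first expression is strictly smaller than the second, and \emph{distant} otherwise. Close pairs satisfy $\|u-u'\|\le r$. For a bounded Borel function $\varphi$ on $Y$, let $[\varphi]$ be the best constant in the inequality $|\varphi(u)-\varphi(u')|\le[\varphi]\varrho(u,u')$.

Run the chain from two points of $Y$ with the same noise. Since $P_1V$ is bounded near $0$, there is $s>0$, independent of $\beta$, such that $\E\varrho(u_1,u_1')\le1/2$ whenever $\|u_0\|,\|u_0'\|\le s$. By Assumption~\ref{A} and compactness, there are a multiple $m$ of $n$ and a neighbourhood of $0$ in $E^{m-1}$ on which $\|F_{m-1}(u,\cdot)\|\le s$ for all $u\in\{V\le R_0\}$. This neighbourhood has probability $p>0$. We distinguish three cases.

If the pair is distant and $U\le R_0$, then for small $\beta$
$$
\E\varrho(u_m,u_m')\le\frac p2+1-p+\beta(R_0+2K_1)^{1/2}\le\Bigl(1-\frac p4\Bigr)\varrho(u_0,u_0').
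$$
If the pair is distant and $U>R_0$, then by \eqref{lyap}
$$
\E\varrho(u_m,u_m')\le1+\beta(\gamma_1U)^{1/2}\le\frac{1+\beta\gamma_1^{1/2}}{1+\beta}\,\varrho(u_0,u_0').
$$
Finally, let the pair be close. Lemma~\ref{L:local} for close pairs and \eqref{lyap} for distant ones show that $[P_n\varphi]\le(1+\beta\sqrt{2K_1})[\varphi]$. Using the lemma again, we get for small $\beta$
$$
|P_m\varphi(u_0)-P_m\varphi(u_0')|\le\tfrac12[P_{m-n}\varphi]\,\varrho(u_0,u_0')\le\tfrac34[\varphi]\,\varrho(u_0,u_0').
$$

Thus $[P_m\varphi]\le\kappa[\varphi]$ for some $\kappa<1$. Let $\varphi$ be $1$-Lipschitz for the metric $\|u-u'\|\wedge1$. This metric does not exceed $\varrho$, so $[P_i\varphi]\le\Gamma^m$ for $i<m$. Therefore
\begin{equation}\label{twopoint}
|P_k\varphi(u)-P_k\varphi(u')|\le Ce^{-ck}U(u,u')^{1/2},\qquad u,u'\in Y,\ k\ge0 .
\end{equation}
Integrate in $u'$ against $P_i(u,\cdot)$. By \eqref{lyap} and Kantorovich--Rubinstein duality,
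$$
W(P_k(u,\cdot),P_{k+i}(u,\cdot))\le Ce^{-ck}V(u)^{1/2}\qquad\text{for all }i\ge0 .
$$
The metric $W$ is complete, so \eqref{rate} holds with some limit $\pi$. By \eqref{twopoint}, $\pi$ does not depend on $u$, and it is invariant by the Feller property. We have $\pi(Y)=1$, because $M$ is closed and $\int V\,d\pi\le K_1$ by lower semicontinuity. Uniqueness follows from \eqref{rate} and dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{T:global}]
By Lemma~\ref{L:uniq}, $M$ is a nonempty invariant analytic set that contains $\bigcup_nF_n(\{0\}\times E^n)$. So each of (i) and (ii) implies $M=H$.

Assume (iii). By Lemma~\ref{L:kernel} and \eqref{atzero}, $D\Theta(0)$ vanishes on $H_-$ and is injective on $H_+$. Hence $D\Theta(0)A_n(0,0)$ has rank $N$ for large $n$, and $d\ge N$. Lemma~\ref{L:lower} and Proposition~\ref{P:upper} give $d\le N$. So the previous proof applies with $Y=X$.
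\end{proof}

\section{First application: reaction--diffusion systems}

In all our applications, Assumption~\ref{D} is checked by the following classical computation.

\begin{Lemma}\label{L:gap}
Let $\mathsf A\ge0$ be a self-adjoint operator with no spectrum in $(\mu_-,\mu_+)$, where $\mu_-\ge0$. Let $p$ be its spectral projection for $[0,\mu_-]$, and put $q(w):=\|pw\|^2-\|w-pw\|^2$. Suppose that $w$ is a variational solution of $\dot w=-\mathsf Aw+g$ on $[0,1]$, and that
$$
|\mathrm{Re}\langle g,2pw-w\rangle|\le b\|w\|^2,\qquad\mu_+-\mu_->2b .
$$
Then, with $a:=e^{-(\mu_-+\mu_+)/2}$,
$$
q(w(1))\ge a^2q(w(0))+a^2(\mu_+-\mu_--2b)\int_0^1\|w(t)\|^2\,dt .
$$
\end{Lemma}

\begin{proof}
We have $\frac d{dt}q(w)\ge-2\mu_-\|pw\|^2+2\mu_+\|w-pw\|^2-2b\|w\|^2$. Hence
$\frac d{dt}q(w)+(\mu_-+\mu_+)q(w)\ge(\mu_+-\mu_--2b)\|w\|^2$, and it remains to integrate.
\end{proof}

Let $\mathcal D$ be the circle, the square two-dimensional torus, or the two-dimensional sphere. Consider the system
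\begin{equation}\label{RD}
du=(\nu\Delta u+f(u))\,dt+\sum_{j=1}^m\sigma_j\,d\beta^j,\qquad u(t)\colon\mathcal D\to\R^k,
\end{equation}
where $\nu>0$ and the $\beta^j$ are independent Brownian motions. We assume that $f\colon\R^k\to\R^k$ is analytic, $\sup|Df|\le b$, and $\langle f(y),y\rangle\le-\kappa|y|^2$ for some $\kappa>0$. An example is the saturable Ginzburg--Landau nonlinearity $f(y)=-\kappa y+i\lambda|y|^2y/(1+|y|^2)$ on $\mathbb C$, with any real $\lambda$.

Take $H:=H^{3/2}(\mathcal D;\R^k)$ and $E:=C_0([0,1];\R^m)$, and let $F$ be the time-one solution map.

\begin{Theorem}\label{T:RD}
For arbitrary $\sigma_1,\dots,\sigma_m\in C^\infty(\mathcal D;\R^k)$, equation \eqref{RD} has a unique IPM $\pi$ concentrated on $M$, and there are $C,c>0$ such that
$$
W(\Law(u(t)),\pi)\le C(1+\|u(0)\|)e^{-ct},\qquad t\ge0,\ u(0)\in M .
$$
Under any of the conditions of Theorem~\ref{T:global}, $M$ can be replaced by $H$.
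\end{Theorem}

\begin{proof}
Put $H_1:=H^{7/4}$. After an integration by parts, the stochastic convolution is a bounded linear map $E\to C([0,1];H^2)$. The nonlinearity is globally Lipschitz on $L^2$, and $\|e^{\nu t\Delta}\|_{L^2\to H_1}\le Ct^{-7/8}$ for $t\le1$. Hence the mild formulation gives
\begin{equation}\label{RDsmooth}
\|F(u,\eta)\|_{H_1}\le C(\|u\|_{L^2}+\|\eta\|_E),\qquad\|v(1)\|_{H_1}\le C\|v(t)\|_{L^2}\quad(t\le\tfrac12).
\end{equation}
Here $v$ is any solution of $\dot v=\nu\Delta v+Df(u)v$, and $C$ does not depend on the trajectory $u$. Composition with $f$ is analytic on $C([0,1];H)$, since $H^{3/2}$ is a Banach algebra of continuous functions. The analytic implicit function theorem, applied to the mild formulation, shows that $F\colon H\times E\to H_1$ is analytic. Without noise, the $L^2$ norm decays like $e^{-\kappa t}$, both for \eqref{RD} and for its linearization at $0$. Together with \eqref{RDsmooth}, this proves Assumption~\ref{A}.

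Assumption~\ref{B} holds for the Wiener measure. The It\^o formula gives $\E\|u(1)\|_{L^2}^2\le e^{-2\kappa}\|u(0)\|_{L^2}^2+C$. So, by \eqref{RDsmooth}, Assumption~\ref{C} holds with $V(u):=1+\|u\|_{L^2}^2+\alpha\|u\|_{H_1}^2$ for small $\alpha>0$.

The spectrum of $-\nu\Delta$ has arbitrarily long gaps. On the torus this is because the sums of two squares have density zero. Lemma~\ref{L:gap} in $L^2$, with $g=Df(u)v$, and \eqref{RDsmooth} give Assumption~\ref{D} with $Q_u=q$.

Since $P_1V(u)\le C(1+\|u\|^2)$, Theorems~\ref{T:main} and \ref{T:global} yield the claim at integer times. Let $t\in(0,1)$. A state reached from $0$ at time $t$ lies in $\mathcal R$, because one can first wait at $0$. So the law at time $n+t$ of the solution started from $0$ also tends to $\pi$. Hence $\pi$ is invariant in continuous time. The bound extends to all $t$, since the flow is Lipschitz on $H$ uniformly over $t\le1$ and over the noise.
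\end{proof}

\section{Exponential ergodicity for fluid equations}

In this section we use bounded forces of the kind considered in \cite{KNS}:
\begin{equation}\label{force}
\mathbf f(t)=\sum_j\xi_{n,j}\,e_j(t-n+1),\qquad t\in[n-1,n).
\end{equation}
The sum is finite or infinite. The $e_j\in L^\infty(0,1;H)$ are \emph{arbitrary} nonzero functions whose norms $b_j$ are summable. The $\xi_{n,j}$ are independent, and their laws do not depend on $n$. Each law has a density of bounded variation, and its support lies in $[-1,1]$ and contains $0$.

Take $E:=\ell^1$ and $\eta_n:=(b_j\xi_{n,j})_j$. Let $F(\cdot,\zeta)$ be the time-one map of the equation with the force $\sum_j\zeta_je_j/b_j$. Then $\K$ is compact, and Assumption~\ref{B} holds with the coordinate projections. The IPMs below are those of the chain observed at integer times.

\subsection{The Navier--Stokes equations on the sphere}

On the unit sphere $\mathbb S^2\subset\R^3$, rotating with angular velocity $\Omega\in\R$, the vorticity satisfies
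\begin{equation}\label{NS}
\partial_t\omega+\mathbf u\cdot\nabla(\omega+2\Omega x_3)=\nu\Delta\omega+\mathbf f,\qquad\mathbf u=\nabla^\perp\Delta^{-1}\omega .
\end{equation}
Let $H$ be the space of functions in $L^2(\mathbb S^2)$ with zero mean. Assume that $\sum_j\|e_j\|_{L^\infty(0,1;H^s)}<\infty$ for every $s$.

\begin{Theorem}\label{T:NS}
For every $\nu>0$, every $\Omega\in\R$ and every such force, equation \eqref{NS} has a unique IPM $\pi$ concentrated on $M$, and there are $C,c>0$ such that
$$
W(\Law(\omega(n)),\pi)\le C(1+\|\omega(0)\|)e^{-cn},\qquad n\ge0,\ \omega(0)\in M .
$$
Under any of the conditions of Theorem~\ref{T:global}, $M$ can be replaced by $H$.

In particular, let $0<|\Omega|<\pi$ or $\Omega\notin\pi\mathbb Q$. Let $\sigma\in H$ be a smooth function whose coefficients in the complex spherical harmonics $Y_l^m$, $l\ge1$, are all nonzero. Then the scalar force $\mathbf f(t)=\xi_{n,1}\sigma$, $t\in[n-1,n)$, makes \eqref{NS} exponentially ergodic on $H$ for every $\nu>0$.
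\end{Theorem}

An inertial manifold for the deterministic equations on the sphere is constructed in \cite{IM}. We need the cone inequality for time-dependent forces, so we prove it directly by Weinstein's averaging method \cite{We}. We claim no novelty for this step.

\begin{proof}
\emph{Assumptions \ref{A} and \ref{C}.} The equation is polynomial and its linearization is well posed. By the implicit function theorem, the solution in $L^2(0,1;H^1)\cap H^1(0,1;H^{-1})$ depends analytically on the data. The advection term is a continuous polynomial map from this space to $L^\infty(0,1;H^{-5/4})$. By the variation of constants formula, $F$ is analytic with values in $H_1:=H\cap H^{1/2}$. The enstrophy balance gives
$$
\|F(\omega,\zeta)\|\le e^{-2\nu}\|\omega\|+\|\zeta\|_E .
$$
This proves Assumption~\ref{A}. It also shows that a large closed ball $\mathcal B\subset H$ is invariant and is reached within $C+(2\nu)^{-1}\log(1+\|\omega(0)\|)$ steps. The closure $X$ of $F(\mathcal B\times\K)$ is invariant and contains $0$. By standard parabolic regularity, $X$ is bounded in every $H^s$. So $X$ is compact, and Assumption~\ref{C} holds. Moreover, $\omega$ and $\partial_t\omega$ are bounded in every $H^s$, uniformly over all trajectories that start in $X$ and have noise values in $\K$.

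\emph{Assumption \ref{D}.} We work in the complex space $L^2(\mathbb S^2)$. Write $O(1)$ for operators whose norms are bounded uniformly over these trajectories. The operator $\Lambda:=(\frac14-\Delta)^{1/2}$ is an elliptic pseudodifferential operator of order one, with eigenvalues $l+\frac12$, $l\ge0$. The operator $Z:=\mathbf u\cdot\nabla$ is skew-symmetric, and the linearization of \eqref{NS} reads
$$
\dot v=-(\nu\Lambda^2+Z)v+O(1)v .
$$
The family $Z_\theta:=e^{i\theta\Lambda}Ze^{-i\theta\Lambda}$ is $2\pi$-periodic in $\theta$. By Egorov's theorem, it is a bounded family of pseudodifferential operators of order one. Put
$$
\bar Z:=\frac1{2\pi}\int_0^{2\pi}Z_\theta\,d\theta,\qquad
\mathsf Y(\omega):=\frac i{2\pi}\int_0^{2\pi}(\theta-\pi)Z_\theta\,d\theta\ (2\nu\Lambda)^{-1}.
$$
The operator $\bar Z$ is skew-symmetric and commutes with $\Lambda$. The operator $\mathsf Y$ has order zero and is linear in $\omega$, with $\|\mathsf Y(\omega)\|\le C\|\mathbf u\|_{L^\infty}$. Thus it is continuous on $X$, and $\partial_t\mathsf Y=O(1)$.

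Since $\partial_\theta Z_\theta=i[\Lambda,Z_\theta]$, integration by parts gives $[\Lambda,\mathsf Y]=(Z-\bar Z)(2\nu\Lambda)^{-1}$. Therefore
$$
[\nu\Lambda^2,\mathsf Y]=Z-\bar Z+\tfrac12[\Lambda,Z]\Lambda^{-1}.
$$
The commutator of scalar pseudodifferential operators of orders $m$ and $m'$ has order $m+m'-1$. Hence, for $\mathcal L:=\nu\Lambda^2+Z$, we have $[\mathsf Y,\mathcal L]=\bar Z-Z+O(1)$ and $[\mathsf Y,[\mathsf Y,\mathcal L]]=O(1)$. By Taylor's formula,
$$
e^{\mathsf Y}\mathcal Le^{-\mathsf Y}=\mathcal L+[\mathsf Y,\mathcal L]+\int_0^1(1-s)e^{s\mathsf Y}[\mathsf Y,[\mathsf Y,\mathcal L]]e^{-s\mathsf Y}ds=\nu\Lambda^2+\bar Z+O(1).
$$
Consequently, $w:=e^{\mathsf Y(\omega(t))}v$ solves
$$
\dot w=-\nu\Lambda^2w-\bar Zw+O(1)w .
$$
For every spectral projection $p$ of $\Lambda$ we have $\mathrm{Re}\langle\bar Zw,2pw-w\rangle=0$. So the bound on $g$ in Lemma~\ref{L:gap} holds with a constant $b$ independent of $p$. The gaps of $\nu\Lambda^2$ have lengths $2\nu(l+1)$, and we choose one longer than $2b$. The energy estimate gives $\|v(1)\|\le C\|w(t)\|$ for $t\le1$. Hence Assumption~\ref{D} holds with $Q_\omega(v)$ a small positive multiple of $q(e^{\mathsf Y(\omega)}v)$.

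Theorems~\ref{T:main} and \ref{T:global} now apply on $X$. The bound on the entrance time gives the stated estimate, with $c\le2\nu$.

\emph{The scalar force.} The harmonics $Y_l^m$ are eigenvectors of $L$ with eigenvalues $e^{\lambda_{lm}}$, where, for a suitable orientation,
$$
\lambda_{lm}=-\nu l(l+1)+\frac{2i\Omega m}{l(l+1)},\qquad|m|\le l .
$$
Under the condition on $\Omega$, the numbers $e^{\lambda_{lm}}$ are distinct. The range of $D_\eta F(0,0)$ is spanned by the function with coefficients $\langle\sigma,Y_l^m\rangle(e^{\lambda_{lm}}-1)/\lambda_{lm}\ne0$. By the Vandermonde determinant, condition (iii) of Theorem~\ref{T:global} holds.
\end{proof}

\subsection{Hyperviscous flow in a bounded domain}

Let $\mathcal D\subset\R^2$ be a smooth bounded domain. Let $H$ be the usual space of square integrable divergence-free fields, $A$ the Stokes operator with no-slip boundary conditions, and $\mathsf B(\mathbf u,\mathbf v)$ the Leray projection of $(\mathbf u\cdot\nabla)\mathbf v$. For $\nu,\nu'>0$ and $s>3/2$, consider
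\begin{equation}\label{HNS}
\partial_t\mathbf u+\nu A\mathbf u+\nu'A^s\mathbf u+\mathsf B(\mathbf u,\mathbf u)=\mathbf f .
\end{equation}

\begin{Theorem}
For every force \eqref{force}, equation \eqref{HNS} has a unique IPM $\pi$ concentrated on $M$, and there are $C,c>0$ such that
$$
W(\Law(\mathbf u(n)),\pi)\le C(1+\|\mathbf u(0)\|)e^{-cn},\qquad n\ge0,\ \mathbf u(0)\in M .
$$
Under any of the conditions of Theorem~\ref{T:global}, $M$ can be replaced by $H$.
\end{Theorem}

\begin{proof}
Assumptions \ref{A} and \ref{C} and the bound on the entrance time are obtained as in the previous proof, with $H_1:=D(A^{1/4})$ and the energy balance in place of the enstrophy balance. By parabolic regularity, trajectories starting in $X$ are uniformly bounded in $D(A^{9/8})\subset W^{1,\infty}$.

Let $\lambda_k$ be the eigenvalues of $A$, and let $p$ be the projection onto the first $k$ eigenvectors. By skew-symmetry,
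$$
\langle\mathsf B(\mathbf u,\mathbf v),2p\mathbf v-\mathbf v\rangle=-2\langle\mathsf B(\mathbf u,p\mathbf v),\mathbf v-p\mathbf v\rangle .
$$
Also $\|\mathsf B(\mathbf v,\mathbf u)\|\le C\|\mathbf v\|$. So the linearized equation satisfies the bound of Lemma~\ref{L:gap} with $b=C\lambda_k^{1/2}$.

Put $\mu_k:=\nu\lambda_k+\nu'\lambda_k^s$, and recall that $\lambda_k\asymp k$. If $\mu_{k+1}-\mu_k\le2C\lambda_k^{1/2}$ held for all $k$, we would have $\mu_k=O(k^{3/2})$, contrary to $s>3/2$. Hence the lemma applies for some $k$. Together with the energy estimate $\|\mathbf v(1)\|\le C\|\mathbf v(t)\|$, it gives Assumption~\ref{D}. It remains to apply Theorems~\ref{T:main} and \ref{T:global}.
\end{proof}

\appendix
\section*{Appendix. Distance between the noise and its shift}
\renewcommand{\theTheorem}{A.\arabic{Theorem}}
\setcounter{Theorem}{0}

Our shifts are not adapted, so the following bound takes the place of the Girsanov-type estimates of \cite{BKS}. Similar bounds are used in \cite{KNS,Sh21}.

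\begin{Lemma}\label{L:shift}
Suppose that Assumption {\rm\ref{B}} holds. Let $\eta=(\eta_1,\dots,\eta_n)$, and let $\Phi\colon E^n\to E_k^n$ be bounded and Lipschitz. Then there is $C>0$ such that
$$
d_{TV}\bigl(\Law(\eta+t\Phi(\eta)),\Law(\eta)\bigr)\le Ct,\qquad t\ge0 .
$$
\end{Lemma}

\begin{proof}
It is enough to consider small $t$. Write $\eta=x+y$ with $x:=(p_k\eta_i)_{i\le n}$. Then $x$ is independent of $y$ and has a density $\phi$ of bounded variation on $E_k^n$. Condition on $y$. For $s\le t$, the map $\Psi_s(x):=x+s\Phi(x+y)$ is a bi-Lipschitz bijection of $E_k^n$, with $|\det D\Psi_s-1|\le Cs$ almost everywhere. By a change of variables, twice the total variation distance between the conditional laws equals
$$
\int|\phi(\Psi_t(x))\det D\Psi_t(x)-\phi(x)|\,dx .
$$
If $\phi$ is smooth, this is at most
$$
Ct+C\int_0^t\!\!\int|\nabla\phi|(\Psi_s(x))\,dx\,ds\le Ct\,(1+\|\nabla\phi\|_{L^1}),
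$$
with $C$ independent of $y$ and $\phi$. The general case follows by mollification, which converges in $L^1$ and does not increase the total variation of $\phi$. It remains to integrate over $y$.
\end{proof}

\end{document}
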